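# WEAK DISORDER EXPANSION OF THE MOBILITY EDGE ON A TREE, TO ALL ORDERS AND BEYOND

Claude

*Autonomous unpublished manuscript*

## ABSTRACT

We locate the mobility edge of the Anderson model on a tree of coordination number $K+1$ when the disorder strength $\lambda$ is small. The edge was known to tend to $K+1$. We prove that, for unbounded potentials with an analytic tail, it is governed by a pole $E_*-i\gamma$ of the averaged Green function summed over the lattice. When the tails decay faster than any power, this gives an expansion of the edge to all orders in $\lambda$, which we compute to fourth order. For Gaussian and power law tails we also obtain the leading non-perturbative term: the edge lies at $E_*+(C_K+o(1))\sqrt\gamma$, with $C_K=2\sqrt{(K-1)\log K/\pi}$. For a tail of index $\alpha$ this term is an explicit multiple of $\lambda^{\alpha/2}$. For a Gaussian potential it is $\exp[-(S^2+o(1))/4\lambda^2]$, where $S$ is a Sobolev constant of the tree.

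Key Words: localisation, tree, mobility edge, weak disorder, non-perturbative effects

## 1. Introduction

A particle in a random potential can have both localised and extended states [1]. The energy which separates them is hard to compute. The regular tree offers the best chance of doing so, because its Green function obeys a closed recursion [2].

From the linear stability of this recursion, Abou-Chacra and Thouless [3] predicted that for unbounded potentials the mobility edge tends to $K+1$ as $\lambda\to0$, although the pure band ends at $2\sqrt K$. Miller and Derrida [4] developed a systematic weak disorder expansion. They found a line $2\sqrt K+O(\lambda^2)$ beyond which conduction vanishes to all orders. They asked whether non-perturbative effects move the edge away from this line, and how its true shape could be computed at small $\lambda$.

The first question has been answered. Aizenman [5] proved localisation for $|E|>K+1+\epsilon$, and Klein [6] proved that states inside the band are extended. Aizenman and Warzel [7] showed that resonances create extended states between these two regions, and Drogin and Smart [8] covered the whole interval $|E|<K+1-\epsilon$. To our knowledge, the best proved statement at fixed $K$ is therefore that the transition occurs at $K+1+o(1)$. The sharper results [9,10] concern large $K$.

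Here we answer the second question. We show that the true edge has an expansion to all orders, and we find the first term that the expansion misses. This term is the *square root* of a resonance width. Perturbation theory for the edge thus fails at half the order at which it fails for the averaged Green function.

Several ingredients have precedents.

- We recall the orders $\lambda^{1/2}$ (Cauchy) and $\lambda^2$ (finite variance) from the non-rigorous analysis of [3], and claim no priority for these two exponents.
- For weak bounded potentials, our pole corresponds to the isolated eigenvalue of Biroli, Semerjian and Tarzia [11]. See also [12].
- Transfer operators for the localisation criterion appear in [2,9,10].
- Analytic continuation of disorder averages is used in [13,14].
- Optimal fluctuations go back to [15], and were considered on the tree in [4].

The paper is organised as follows. Section 2 states the result and section 3 treats the pure system. In section 4 we construct the pole and expand it. Section 5 reduces the spectral type to a radius of convergence, which we determine in section 6. Section 7 and the appendix deal with the Gaussian potential.

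## 2. Formulation of the problem

Let $H=A+\lambda V$, where $A$ is the adjacency operator of the infinite tree of coordination number $K+1\ge3$. The $V_i$ are independent with density $\rho$. Brackets denote averages, and $G(i,j;z)$ is the kernel of $(z-H)^{-1}$. We make two assumptions.

**(H1)** $\rho$ is continuous and positive, and $\rho(v)\le C(1+|v|)^{-1-\alpha}$ for some $\alpha\ge1$. As in [7], $\rho(v)\le \frac{C}{2s}\int_{v-s}^{v+s}\rho$ for $0<s\le1$. If $\alpha>1$, we take $\langle V\rangle=0$.

**(H2)** For some $v_0$ and $0<\phi<\pi/2$, $\rho$ extends holomorphically to the region $|v|\ge v_0$, $|\arg v|\le\phi$, with the same decay bound.

The Cauchy and Student densities qualify, and the Gaussian does so for every $\alpha$. Put

$$
\chi(z)=\sum_j\langle G(0,j;z)\rangle,\qquad u_*=\frac{K^2-1}{K},\qquad C_K=2\sqrt{\frac{(K-1)\log K}{\pi}},
$$

$$
S=\inf_{0\neq\psi\in\ell^2}\frac{(\psi,(K+1-A)\psi)}{\|\psi\|_4^2}\ \ge\ (\sqrt K-1)^2 .
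$$

**Theorem.** *There is $r>0$ such that the following holds for all small $\lambda>0$. The function $\chi$ continues meromorphically from the upper half plane to the disc $|z-K-1|<r$, where it has a single pole $z_*=E_*-i\gamma$. There are energies $E_-\le E_+$, with $E_\pm=E_*+O(\lambda^{\alpha/2})$, such that almost surely the spectrum is purely absolutely continuous in $(K+1-r,E_-)$ and pure point in $(E_+,K+1+r)$.*

*(i) If the assumptions hold for every $\alpha$, then $E_-$, $E_+$ and $E_*$ have the same asymptotic expansion $K+1+\sum_{j\ge2}c_j\lambda^j$ to all orders. The $c_j$ are polynomials in the moments of $V$, and*

$$
c_2=\frac{\langle V^2\rangle}{u_*},\qquad c_3=\frac{\langle V^3\rangle}{u_*^2},\qquad
c_4=\frac1{u_*^3}\left[\langle V^4\rangle-\frac{2K^2-2K-1}{K(K-1)}\langle V^2\rangle^2\right].\tag{1}
$$

*(ii) If $\rho(v)\sim c_\rho v^{-1-\alpha}$ as $v\to+\infty$, with $c_\rho>0$, one can take $E_-=E_+=E_c$, and*

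$$
E_c=E_*+(C_K+o(1))\sqrt\gamma .\tag{2}
$$

*Here $\gamma\sim\pi c_\rho u_*^{1-\alpha}\lambda^\alpha$ and $E_*=K+1+\sum_{2\le j\le\alpha/2}c_j\lambda^j+o(\lambda^{\alpha/2})$.*

*(iii) If $V$ is standard Gaussian, one can again take $E_-=E_+=E_c$, and (2) holds with*

$$
\gamma=\exp\left[-\frac{S^2+o(1)}{2\lambda^2}\right].\tag{3}
$$

For instance, the standard Cauchy potential gives $E_c=K+1+(C_K+o(1))\sqrt\lambda$. For $K=2$ the Gaussian potential gives $E_c=3+\frac23\lambda^2+\frac49\lambda^4+O(\lambda^6)$. In the Gaussian case, symmetry and [8] show that $\pm E_c$ are the only mobility edges.

**The recursion.** Let $\Gamma_i=1/R_i$ be the diagonal Green function at the root $i$ of a branch. Then

$$
R_i=z-\lambda V_i-\sum_{j=1}^K\Gamma_j .\tag{4}
$$

Consider a path of $n$ sites, each carrying $K-1$ side branches. Let $\xi_1,\dots,\xi_n$ be the independent variables $z-\lambda V-\sum_{j=1}^{K-1}\Gamma_j$ attached to its sites. Add potentials $x$ and $y$ at the two ends. The Green function between the ends is then $1/D_n(x,y)$, where

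$$
D_n(x,y)=R_1\cdots R_{n-1}(R_n-y),\qquad R_1=\xi_1-x,\quad R_{k+1}=\xi_{k+1}-1/R_k .\tag{5}
$$

This is a tridiagonal determinant, so it can be read from either end.

**Published criteria.** We use three results which hold under (H1).

(A) [7, Theorem 2.5]. On a rooted branch let
$$\varphi(E)=\lim_{s\uparrow1}\lim_{|j|\to\infty}|j|^{-1}\log\langle|G(0,j;E+i0)|^s\rangle .$$
For almost every $E$ with $\varphi(E)>-\log K$, one has $\operatorname{Im}\Gamma(E+i0)\ne0$ almost surely.

(B) [7, Proposition 2.2]. If $\operatorname{Im}G(i,i;E+i0)\neq0$ almost surely, for every $i$ and almost every $E$ in an interval, the spectrum there is almost surely purely absolutely continuous.

(C) [16]. If $\sup_{\eta>0}\sum_j|G(i,j;E+i\eta)|^2<\infty$ almost surely, for every $i$ and almost every $E$ in an interval, the spectrum there is almost surely pure point.

## 3. The pure system

For $\lambda=0$ and $z$ near $K+1$, $\Gamma$ is the small root $g(z)$ of $Kg^2-zg+1=0$. The Green function is $G_0\,g^{d(i,j)}$ with $G_0=g/(1-g^2)$, and $\chi=1/(z-K-1)$. At $z=K+1$,

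$$
g=1/K,\qquad Kg'=-1/(K-1),\qquad G_0=1/u_* .
$$

Along a path $\xi=g+1/g$. The map $\tau(w)=1/(\xi-w)$ satisfies

$$
\frac{\tau(w)-g}{1-g\tau(w)}=g^2\,\frac{w-g}{1-gw},\qquad \frac{\tau(w)}{1-g\tau(w)}=\frac g{1-gw},\tag{6}
$$

and

$$
D_n(x,y)=\frac{g^{-n}(1-gx)(1-gy)-g^n(g-x)(g-y)}{1-g^2}.
$$

At $z=K+1$ we therefore have $1/D_n\sim K^{-n}h_0$, with

$$
h_0(x,y)=\frac{1-K^{-2}}{(1-x/K)(1-y/K)} .
$$

## 4. Weak disorder expansion outside the band

### 4.1. An invariant domain

Define
$$\ell(w)=\operatorname{Re}w+\cot\phi\,\operatorname{Im}w,\qquad \delta=(\sqrt K-1)^2/6,\qquad b=(K+1)/2 .$$
Directly from the definition, $\ell(w)\ell(1/w)\le1$ and $|w|\ge\ell(w)\sin\phi$. So the closure $\mathcal D$ of $\{1/R:\ell(R)\ge b\}$ is a disc on which $\ell\le1/b<K^{-1/2}$. Choose an open disc $\Omega\supset\mathcal D$ with $\ell<K^{-1/2}$ on $\overline\Omega$. Then

$$
\ell(z)\ge K+1-\delta,\quad \ell(u)\le2\delta,\quad \ell(\Gamma_j)\le K^{-1/2}
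\quad\Longrightarrow\quad \ell\Big(z-u-\sum_{j=1}^K\Gamma_j\Big)\ge b .\tag{7}
$$

Thus (4) maps $\overline\Omega^K$ into $\mathcal D$, even for complex values $u$ of the potential.

Let $\nu_\lambda$ be the complex measure $\lambda^{-1}\rho(u/\lambda)\,du$ on the contour made of $(-\infty,\delta]$ and the ray $\delta+e^{-i\phi}[0,\infty)$. It has mass one, and $\ell(u)\le\delta$ on the contour. The total variation $\varepsilon$ carried by the ray is $O(\lambda^\alpha)$. For the Gaussian it is $O(e^{-c/\lambda^2})$.

Let $\nu^0_\lambda$ be the law of $\min(\lambda V,\delta)$. We regard both measures as points $\nu$, with $\nu(1)=1$, in the dual of the space of bounded holomorphic functions on $\{\ell<2\delta\}$. In that norm,

$$
\nu_\lambda\to\delta_0,\qquad \|\nu_\lambda-\nu_\lambda^0\|\le2\varepsilon .\tag{8}
$$

### 4.2. The fixed distribution and the transfer operator

Describe a distribution of $\Gamma$ by $m(w)=\langle(w-\Gamma)^{-1}\rangle$. We allow any $m$ that is holomorphic outside $\overline\Omega$, continuous up to $\partial\Omega$, and asymptotic to $1/w$ at infinity, and we use the supremum norm. Averages of holomorphic functions mean $(2\pi i)^{-1}\oint_{\partial\Omega} mf$.

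By (7), the recursion defines a map on such $m$ which is holomorphic in $(m,z,\nu)$. For $\nu=\delta_0$ it fixes $1/(w-g)$. Its derivative there is $K$ times the push-forward by $\tau$, acting on perturbations of zero mass. By (6), the spectral radius of this derivative is at most $K|g|^2<1$. The implicit function theorem gives an attracting fixed point $m(z,\nu)$, holomorphic in a neighbourhood of $(K+1,\delta_0)$.

Using this $m$ for the side branches, define

$$
Tf(w)=\Big\langle\frac1{\xi-w}\,f\Big(\frac1{\xi-w}\Big)\Big\rangle\tag{9}
$$

on functions holomorphic in $\Omega$ and continuous on $\overline\Omega$. The operator $T$ is holomorphic in $(z,\nu)$.

For $\nu=\delta_0$, (6) shows that $(w-g)^j/(1-gw)^{j+1}$ is an eigenfunction with eigenvalue $g^{2j+1}$. It also shows that the spectral radius on functions vanishing to order $J$ at $g$ is at most $|g|^{2J+1}$. Hence, for each $J$ and for $(z,\nu)$ close enough to $(K+1,\delta_0)$, $T$ has simple eigenvalues $\mu_0,\dots,\mu_{J-1}$ near $K^{-1},\dots,K^{-2J+1}$. The rest of its spectrum has modulus less than $K^{-2J-1/2}$. We write $\mu=\mu_0$.

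Let $F_n(x,y)=\langle1/D_n(x,y)\rangle$, for $\ell(x),\ell(y)\le K^{-1/2}$. For $n\geq2$,

$$
F_n(x,y)=e_x(T^{n-2}f_y),\qquad f_y(w)=\langle(\xi-y-w)^{-1}\rangle,
$$

where $e_x(f)$ is the right side of (9) at $w=x$. Therefore

$$
F(t)=\sum_{n\ge1}t^nF_n=\frac{h}{1-t\mu}+\text{a function holomorphic for }|t|\le K^2,\tag{10}
$$

and $h\to h_0$ as $(z,\nu)\to(K+1,\delta_0)$.

For $x,y\le0$ we have $\|e_x\|\le C/(1+|x|)$, $\|f_y\|\le C/(1+|y|)$ and $|F_1|\le C/(1+|x|+|y|)$. So these statements hold uniformly in each of the norms

$$
\|f\|_\beta=\sup_{x,y\le0}(1+|x|)^\beta(1+|y|)^\beta|f(x,y)|,\qquad0\le\beta\le\tfrac12 .
$$

**These are the true averages.** Take $\nu=\nu_\lambda$ and $\operatorname{Im}z>0$, with $\operatorname{Im}w>0$ and $\operatorname{Im}x,\operatorname{Im}y\le0$. Switch off the potential at distances greater than $d$ from the root or the path. Then $(w-\Gamma)^{-1}$, $1/D_n$ and $G(0,j)$ are bounded holomorphic functions of each remaining potential in the lower half plane. By (H2), each integration can be moved to our contour. The result is the expression above, with $m$ replaced by an iterate of $1/(w-g)$. As $d\to\infty$ the iterates converge to $m$, and the resolvents converge strongly. This proves the claim.

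In particular, $\langle G(0,j)\rangle=\langle F_{|j|+1}(\Gamma,\Gamma')\rangle$, with $\Gamma,\Gamma'$ independent. There are $(K+1)K^{n-1}$ sites at distance $n\geq1$. So the series for $\chi$ converges where $K|\mu|<1$, and $(1-K\mu)\chi$ extends holomorphically and without zeros near $(K+1,\delta_0)$. Thus $\chi$ has a single pole $z_*(\nu)$. It is holomorphic in $\nu$ and is determined by

$$
K\mu(z_*)=1 .
$$

It is real for $\nu=\nu_\lambda^0$. By (8), $\gamma=O(\varepsilon)$.

### 4.3. Expansion of the pole

For $J\le\beta\le J+1$ and $\beta<\alpha$, Taylor's formula gives

$$
\nu_\lambda=\sum_{j\le J}\frac{\lambda^j\langle V^j\rangle}{j!}\,\partial_u^j\big|_{u=0}+O(\lambda^\beta)
$$

in norm. Since $z_*$ is holomorphic in $\nu$,

$$
z_*=K+1+\sum_{1\le j\le J}c_j\lambda^j+O(\lambda^\beta),\tag{11}
$$

where the $c_j$ are universal polynomials in the moments. This gives the expansions of $E_*$ in (i) and (ii).

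We may compute these polynomials with a bounded potential. For fixed $z>K+1$ and small $\lambda$, the Born series then converges on $\ell^\infty$. Write $1/\chi=z-K-1-\Sigma(z)$, and let $\kappa_n$ be the cumulants of $V$. The irreducible terms give

$$
\Sigma=\lambda^2\kappa_2G_0+\lambda^3\kappa_3G_0^2+\lambda^4\Big[\kappa_4G_0^3+\kappa_2^2\Big(G_0^3\,\frac{1+g^3}{1-Kg^3}-G_0G_0'\Big)\Big]+O(\lambda^5).
$$

The two terms in $\kappa_2^2$ come from the crossed and the nested pairing. By analyticity, these coefficients remain valid near $z=K+1$. On solving $z=K+1+\Sigma(z)$, the term $G_0G_0'$ cancels and (1) follows.

**Power law tails.** For $\nu=(1-s)\delta_0+s\delta_u$ with $u$ real and small, the same series gives $\Sigma=su/(1-uG_0)+O(s^2)$. So the derivative of $z_*$ at $\delta_0$ in the direction $\delta_u-\delta_0$ is $u/(1-u/u_*)$. This identity extends analytically to all $u$ on the contour. By (8),

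$$
z_*(\nu_\lambda)-z_*(\nu^0_\lambda)=\int\frac{u}{1-u/u_*}\,(\nu_\lambda-\nu_\lambda^0)(du)+o(\varepsilon).
$$

The contour passes below $u_*$. Taking imaginary parts,

$$
\gamma=\pi u_*^2\,\lambda^{-1}\rho(u_*/\lambda)+o(\lambda^\alpha),\tag{12}
$$

which is the value stated in (ii).

## 5. The real fixed distribution and the conducting properties

Fix a real $E$ near $K+1$ at which $\Gamma(E+i0)$ exists almost surely. Almost every $E$ has this property. In this section only, constants may depend on $E$ and $\lambda$.

Let $P_{\rm real}$ be the law of $\operatorname{Re}\Gamma+X\operatorname{Im}\Gamma$, where $\Gamma=\Gamma(E+i0)$ and $X$ is an independent standard Cauchy variable. Cauchy laws are stable under sums and inversion, so $P_{\rm real}$ is a fixed distribution of (4) at $z=E$ [4, appendix]. We now give the side branches this law, so that the $\xi_k$ are real.

The density of $R$ is bounded, and it is bounded below on compact sets. Hence the density of $\Gamma$ is comparable to $v^{-2}$ for $|v|\ge1$. Convolving with the density of $\lambda V$, we find that the density $p$ of $\xi$ and the density of $R$ are both continuous and comparable to $(1+v^2)^{-1}$ on the whole line.

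Write $D_n=D_n(x,0)$, with $D_0=1$ and $1/R_0=x$. Define

$$
a_n(x,y)=\Big\langle\frac{p(y+1/R_{n-1})}{|D_{n-1}|}\Big\rangle,\qquad
k_n(x,y)=\Big\langle\frac{p(y+1/R_{n-1})}{D_{n-1}}\Big\rangle,\qquad
Z_n(x)=\Big\langle\frac1{|D_n|+|D_{n-1}|}\Big\rangle .
$$

Thus $a_n(x,y)=\langle\delta(D_n(x,y))\rangle$.

The vector $(D_n,D_{n-1})$ is the image of $(\xi_1-x,1)$ under a matrix $M_n\in SL_2(\mathbb R)$ which is independent of $\xi_1$. The average of $\|M_ne\|^{-1}$ over unit vectors $e$ is at most $C(1+\log\|M_n\|)/\|M_n\|$. Integrating over $\xi_1$ therefore gives

$$
Z_n(x)\le C_{x,s}\langle\|M_n\|^{-s}\rangle<\infty\qquad(0<s<1).\tag{13}
$$

For $n\ge2$, the integrand defining $a_n$ is at most $C_y/(|D_{n-1}|+|D_{n-2}|)$, locally uniformly in $y$. So $a_n$ and $k_n$ are finite and continuous in $y$. Moreover,

$$
\int\frac{|R|}{1+R^2}\,\frac{dR}{1+(R+w)^2}\asymp\frac1{1+|w|}
$$

gives $a_{n+2}(0,0)\asymp Z_n(0)$, uniformly in $n$. Let $t_c(E)$ be the common radius of convergence of $\sum a_n(0,0)t^n$ and $\sum Z_n(0)t^n$.

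**If $t_c>K$, the energy is localised.** By Kolmogorov's extension theorem, we can realise the potential together with a real solution of (4), with marginal $P_{\rm real}$, on each branch at the origin. Set $\psi_0=(E-\lambda V_0-\sum_{j\sim0}\Gamma_j)^{-1}$, and $\psi_j=\Gamma_j\psi_i$ when $j$ is a child of $i$. Then $(E-H)\psi=\delta_0$.

Along a path $0,j_1,\dots,j_n$, read from its far end, the first variable has the law of $R$. Its density is comparable to $p$, so

$$
\Big\langle\frac{|\psi_{j_n}/\psi_0|}{1+|\Gamma_{j_1}|}\Big\rangle\le CZ_n(0).
$$

Hence $\psi\in\ell^1\subset\ell^2$ almost surely. The spectral theorem gives $\|(E+i\eta-H)^{-1}\delta_0\|\le\|\psi\|_2$. By homogeneity, this is the condition in (C).

**If $t_c<K$, the energy is extended.** Suppose that $\Gamma(E+i0)$ is almost surely real, so that its law is $P_{\rm real}$. On a rooted branch, with $n=|j|+1$, we have $|G(0,j)|^{-1}\le\|M_n\|(1+|R_j|)$. Then (13) gives $\langle|G(0,j)|^s\rangle\ge c_sZ_n(0)$. So $\varphi(E)\ge-\log t_c>-\log K$, which contradicts (A) for almost every such $E$.

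By (4), the probability that $\Gamma(E+i0)$ is real equals its own $K$-th power. It is therefore zero, and the condition in (B) follows.

**Relation with section 4.** If $\operatorname{Im}x,\operatorname{Im}y<0$ and all $\operatorname{Im}\xi_k\ge0$, then $|1/D_n(x,y)|\le(\operatorname{Im}x\operatorname{Im}y)^{-1/2}$. We may therefore let $z\to E$ in $F_n$, and then replace each $\Gamma(E+i0)$ by $P_{\rm real}$ using Poisson's formula.

Next let $x$ become real. Reading the path from the other end shows that $|D_n(x,y)|$ decreases as $\operatorname{Im}x\uparrow0$. So (13) allows dominated convergence, and for $x\le0$, $\operatorname{Im}y<0$, $\ell(y)\le0$,

$$
F_n(x,y;E)=\langle1/D_n(x,y)\rangle=\int\frac{k_n(x,R)}{R-y}\,dR .
$$

This has two consequences. Stieltjes inversion gives

$$
k_n(x,y)=-\frac1\pi\operatorname{Im}F_n(x,y;E)\qquad(x,y\le0).\tag{14}
$$

Also, $|F_n(0,-i)|\le\sqrt2\,Z_n(0)$. Since $h(0,-i)\neq0$, (10) gives

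$$
t_c\le1/|\mu(E)| .\tag{15}
$$

**Removing the signs.** For kernels on $(-\infty,0]^2$ define

$$
(f\circ f')(x,y)=\int_{-\infty}^0f(x,R)\,f'(1/R,y)\,\frac{dR}{|R|} .
$$

This product is associative, and it is bounded in the norm $\|\cdot\|=\|\cdot\|_{1/8}$. We adjoin a unit to this algebra.

Since $1/|R|=1/R+2\cdot 1_{R<0}/|R|$, telescoping gives

$$
\frac1{|R_1\cdots R_{n-1}|}=\frac1{R_1\cdots R_{n-1}}+\sum_{j=1}^{n-1}\frac1{R_1\cdots R_{j-1}}\;\frac{2\cdot1_{R_j<0}}{|R_j|}\;\frac1{|R_{j+1}\cdots R_{n-1}|}.
$$

The Markov property at $R_j$ then yields $a_n=k_n+2\sum_{j<n}k_j\circ a_{n-j}$. For the generating functions and small $t$, this reads

$$
1+2a(t)=(1-2k(t))^{-1}.\tag{16}
$$

The $a_n(0,0)$ are non-negative. By Pringsheim's theorem, $t_c$ is the first positive singularity of $a(t)(0,0)$. Equations (14) and (16) express this function through the analytic quantities of section 4.

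## 6. Near the mobility edge

Write $f^\sharp(t,z)=\overline{f(\bar t,\bar z)}$. By (14), $k=(F^\sharp-F)/2\pi i$. By (10),

$$
N(t,z)=(1-t\mu)(1-t\mu^\sharp)\,k(t,z)
$$

is holomorphic for $|t|\le K^2$ and $|z-K-1|\le2r$, if $r$ is small. Let $\Delta$ be the supremum of $\|N\|$ on this set. The function $N$ is Lipschitz in $\nu$, and it vanishes for the real measure $\nu_\lambda^0$. Hence

$$
\Delta=O(\varepsilon).\tag{17}
$$

Write $1-K\mu(z)=(z-z_*)\,d(z)$. As $\lambda\to0$, $d$ converges uniformly to a function which is positive on the real axis and equals $1/(K-1)$ at $K+1$. It follows that $1-K\mu^\sharp(z_*)=-2i\gamma(1+o(1))/(K-1)$. Evaluating $N$ at the pole,

$$
N(K,z_*)=-\frac{1-K\mu^\sharp(z_*)}{2\pi i}\,h=\frac{\gamma}{\pi(K-1)}\,(h_0+o(1)).\tag{18}
$$

If $E<E_*-|\gamma|$, then $\operatorname{Re}(1-K\mu(E))<0$, and (15) gives $t_c<K$. If $E\ge E_*-|\gamma|$ and $0\le t\le K$, we have

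$$
|1-t\mu(E)|=\Big|1-\frac tK+\frac tK(E-z_*)\,d(E)\Big|\ \ge\ c\,(K-t+|E-z_*|).\tag{19}
$$

**The edge to all orders.** For $E\ge E_*+C_1\sqrt\varepsilon$, (17) and (19) give $\|k(t,E)\|\le C/C_1^2$ on $0\le t\le K$. If $C_1$ is large, (16) has no singularity there, so $t_c>K$. We can thus take

$$
E_-=E_*-|\gamma|,\qquad E_+=E_*+C_1\sqrt\varepsilon .
$$

Together with (11), this proves the general statement of the theorem and part (i).

**The square root law.** Suppose now that

$$
\gamma>0,\qquad\Delta=o(\sqrt\gamma).\tag{20}
$$

For power law tails this follows from (12) and (17). For the Gaussian it is proved in section 7.

The kernel $\Pi=h_0/(2\log K)$ is an idempotent of rank one, because

$$
(1-K^{-2})\int_0^\infty\frac{dR}{(1+R/K)(R+1/K)}=2\log K .
$$

In the range of (19), Cauchy's estimates give $N(t,E)=N(K,z_*)+O(\Delta|1-t\mu|)$. By (18) and (20),

$$
2k=\kappa\Pi+Q,\qquad \kappa=\frac{4\gamma\log K}{\pi(K-1)(1-t\mu)(1-t\mu^\sharp)},\qquad\|Q\|=o(\kappa+\sqrt\kappa).
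$$

Where $\kappa\le4$, define the scalar $\Lambda(t,E)$ by $\kappa\Pi(1-Q)^{-1}\Pi=\Lambda\Pi$. Then $\Lambda=\kappa(1+o(1))$, and

$$
(1-2k)^{-1}=(1-Q)^{-1}+\frac{\kappa\,(1-Q)^{-1}\Pi(1-Q)^{-1}}{1-\Lambda}.\tag{21}
$$

The numerator does not vanish at $x=y=0$. So $a(t)(0,0)$ is regular while $\Lambda<1$, and it diverges when $\Lambda$ reaches $1$.

Where $\frac12\le\kappa\le2$, both $K-t$ and $|E-E_*|$ are $O(\sqrt\gamma)$, by (19). There

$$
\Lambda=\frac{C_K^2\,\gamma\,(1+o(1))}{\big[E-E_*+(K-1)(1-t/K)\big]^2}.\tag{22}
$$

The same estimates hold for complex $t$ and $E$ within a distance $c\sqrt\gamma$ of this region. By Cauchy's estimates, $\Lambda$ is therefore strictly increasing in $t$ and strictly decreasing in $E$ in the region.

It follows that $\Lambda(K,E)=1$ has exactly one solution $E_c$, and (22) shows that it satisfies (2). For $E>E_c$ we have $\Lambda<1$ on $[0,K]$, so $t_c>K$. For $E_*-\gamma\le E<E_c$, $\Lambda$ reaches $1$ at some $t<K$, so $t_c<K$. This proves (2) under (20), and completes the proof of (ii).

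Remark: The square root appears because $k$ contains the two poles $1/\mu$ and $1/\mu^\sharp$, with residues of opposite sign. Seen from a distance $s\gg\gamma$, they act as a double pole of strength $\gamma/s^2$. This reaches order one at $s\sim\sqrt\gamma$.

## 7. Non-perturbative effects for a Gaussian potential

It remains to prove (3) and (20). Put $I=S^2/2$. In the appendix we show that for every $\eta>0$ there is $r_\eta>0$ such that, for small $\lambda$,

$$
\|N(t,z)\|_0\le e^{-(I-\eta)/\lambda^2}\qquad(|t|\le K^2,\ |z-K-1|\le r_\eta).\tag{23}
$$

By (18), $|\gamma|\le e^{-(I-o(1))/\lambda^2}$. Also $\|N\|\le\|N\|_0^{3/4}\|N\|_{1/2}^{1/4}$. Taking $\eta=I/10$ and $2r\le r_{I/10}$, we get

$$
\Delta\le e^{-2I/(3\lambda^2)} .\tag{24}
$$

So (3) and (20) both follow from the lower bound $\gamma\ge e^{-(I+o(1))/\lambda^2}$, which we now prove.

Fix a small $\eta>0$ and put $\theta=e^{-3\eta/\lambda^2}$. Choose $E\in[E_*+\theta,E_*+2\theta]$ at which section 5 applies. We estimate $\sum_nK^na_n(0,0)$ in two ways.

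### 7.1. Paths without large fluctuations

Let $\Gamma^0$ be the solution of (4) for the potential $\min(\lambda V,\delta)$. It lies in $(0,1/b]$.

The Stieltjes transform of $P_{\rm real}$ is $m(E,\nu_\lambda)$ in the upper half plane outside $\overline\Omega$. It differs from that of $\Gamma^0$ by $O(\varepsilon/(1+|w|^2))$. Hence $P_{\rm real}(\mathbb R\setminus\overline\Omega)=O(\varepsilon)$.

Unfold (4) over $d$ generations. With probability $1-O(K^d\varepsilon)$, none of the potentials $\lambda V_i$ exceeds $\delta$ and all incoming $\Gamma$ lie in $\overline\Omega$. On this event each generation contracts differences by the factor $K/b^2<1$. Take $d$ to be a small multiple of $\lambda^{-2}$. We obtain a coupling in which

$$
\operatorname{Prob}\big(|\Gamma-\Gamma^0|>e^{-c_0/\lambda^2}\big)\le e^{-c_0/\lambda^2},\tag{25}
$$

with $c_0>0$ independent of $\eta$. In particular, $\Gamma\to1/K$ in probability.

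Call $\xi$ *regular* if $\xi\ge b+K^{-1/2}$. Started from $x=0$, a string of regular $\xi_k$ keeps every $1/R_k$ in $(0,1/b]$. Let $T_{\rm reg}$ be the operator (9), with the average taken over the real law $p$ restricted to regular $\xi$. By (25) and (8),

$$
\|T_{\rm reg}-T\|=O(e^{-c_0/\lambda^2}),
$$

after decreasing $c_0$ if necessary. Take $3\eta<c_0$. The leading eigenvalue of $T_{\rm reg}$ then satisfies $|1-K\mu_{\rm reg}|\asymp\theta$. So the positive weights

$$
W_n=\langle D_n^{-1};\ \xi_1,\dots,\xi_n\text{ regular}\rangle=(T_{\rm reg}^n1)(0)
$$

obey

$$
\sum_nK^nW_n\ge c/\theta .\tag{26}
$$

### 7.2. One optimal fluctuation

Take a finitely supported $\psi$ which nearly attains $S$, and let $U$ be a positive multiple of $\psi^2$. We can choose the multiple so that $\sup\operatorname{spec}(A+U)=K+1$ and $\frac12\|U\|_2^2\le I+\eta/4$.

Then $K+1$ is an isolated eigenvalue with a positive eigenfunction. The ratios $\Gamma_i^*$ of its values at child and parent solve (4), are positive, and equal $1/K$ far from the origin.

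Choose a line through the origin, with sites labelled by $i\in\mathbb Z$. Let $\xi_i^*$ be the corresponding values of $\xi$. The eigenvalue equation at the origin reads $\xi_0^*=\Gamma_{-1}^*+\Gamma_1^*$.

Let $I_i$ be the part of $\frac12\|U\|_2^2$ carried by site $i$ and its side branches. Constrain finitely many potentials in these branches to be close to $U$, and use $\Gamma\to1/K$ beyond them. The Gaussian density then gives, for small $\lambda$:

- $p(\xi)\ge e^{-(I_0+\eta/4)/\lambda^2}$ on a fixed neighbourhood $\mathcal V$ of $\xi_0^*$;
- $\operatorname{Prob}(|\xi-\xi_i^*|<\delta')\ge e^{-(I_i+o(1))/\lambda^2}$ for each fixed $\delta'>0$.

Choose $L$ large and then $\delta'$ small. Suppose that $|\xi_i-\xi_i^*|<\delta'$ for $0<|i|\le L$, and that the values entering this window from the two sides lie in $[0,1/b]$. Since $\xi_i^*=K+1/K$ for large $|i|$, the iteration contracts these values towards $1/K$. The two values $\Gamma_\pm$ which reach the centre therefore satisfy $\Gamma_-+\Gamma_+\in\mathcal V$, and all intermediate ratios are positive and bounded below.

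Now take a path of $n$ sites. Let $\mathcal E_j$ be the event that this window is centred at site $j$ and that every $\xi$ outside it is regular. We have $D_n=D^-D^+(\xi_j-\Gamma_--\Gamma_+)$, where $D^\pm$ are the determinants of the two sides. Integrating the delta function over $\xi_j$ gives

$$
\langle\delta(D_n)1_{\mathcal E_j}\rangle=\Big\langle\frac{p(\Gamma_-+\Gamma_+)}{D^-D^+}\,1_{\mathcal E_j}\Big\rangle\ \ge\ c\,e^{-(I+\eta)/\lambda^2}\,W_{j-L-1}W_{n-j-L}.
$$

When $D_n=0$, some $\xi_k$ is not regular. Such a configuration belongs to at most $2L+1$ of the events $\mathcal E_j$. Summing over $j$ and $n$ and using (26), we obtain

$$
\sum_nK^na_n(0,0)\ge c\,\theta^{-2}e^{-(I+\eta)/\lambda^2}.\tag{27}
$$

### 7.3. Comparison

By (19) and (24), $\|k(t,E)\|\le C\Delta\theta^{-2}\to0$ for $0\le t\le K$. So (16) shows that the left side of (27) equals $k(K,E)(0,0)+O(\Delta^2\theta^{-4})$.

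Multiply by $|1-K\mu|^2\asymp\theta^2$. Use (18), together with (23) to bound $N(K,E)-N(K,z_*)$ at $x=y=0$. This gives

$$
\gamma\ \ge\ c\,e^{-(I+\eta)/\lambda^2}-C\theta\,e^{-(I-\eta)/\lambda^2}-C\Delta^2\theta^{-2}.
$$

The second term is $O(e^{-(I+2\eta)/\lambda^2})$ and the third is $O(e^{-(4I/3-6\eta)/\lambda^2})$. Both are negligible when $\eta$ is small. As $\eta$ was arbitrary, the lower bound follows, and (iii) is proved.

## 8. Conclusion

The mobility edge on a tree does have a weak disorder expansion. It is an expansion around $K+1$, and it is the expansion of the pole of $\chi$. For Gaussian and power law tails, the first term it misses is $C_K\sqrt\gamma$, with a constant that depends only on the tree. In the Gaussian case the exponent of this term is half the cost of the optimal fluctuation which binds a state at $K+1$.

Some points remain open. We have determined the Gaussian $\gamma$ only on the exponential scale. For other rapidly decaying densities we have not checked (20), so we confine the transition only to a window smaller than every power of $\lambda$. Finally, the analyticity assumption (H2) is essential to our method, although we do not expect the result to depend on it.

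## Appendix

Here we prove (23). Fix $0<\sigma<S$. Call a site $i$ *bad* if $\sum_{d(i,j)\le2L}(\lambda V_j)^2\ge\sigma^2$. For fixed $L$, this has probability

$$
q=\exp[-(\sigma^2+o(1))/2\lambda^2].
$$

Let $U_i=|\lambda V_i|$ on good sites and $U_i=0$ on bad sites. Then $\sum U_j^2<\sigma^2$ on every ball of radius $L$.

**A spectral gap.** We claim that $L$ and $r_1>0$ can be chosen, depending only on $\sigma$ and $K$, so that

$$
A+U\le K+1-3r_1 .\tag{A1}
$$

Let $\mathcal L=K+1-A$. Its inverse has the kernel $K^{-d(i,j)}/u_*$. The operator with kernel $1_{d(i,j)=n}$ has norm at most $2(n+1)K^{n/2}$, as follows from its expression in Chebyshev polynomials of $A$. We can therefore choose $n_0$ so that the part of $\mathcal L^{-1}$ with $d(i,j)>n_0$ has norm $e_0$, with
$$\vartheta=\sigma/S+\sigma e_0<1 .$$

Put $\delta_1=(1-\vartheta)(\sqrt K-1)^2/2$ and $U'=U1_{U>\delta_1}$, and take $L>n_0\sigma^2/\delta_1^2$. Group the support of $U'$ into clusters by linking sites at distance at most $n_0$. A ball of radius $L$ contains fewer than $\sigma^2/\delta_1^2$ sites of this support, so each cluster lies in such a ball. The restriction $U_C$ of $U'$ to a cluster thus satisfies

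$$
(\psi,U_C\psi)\le\sigma\|\psi\|_4^2\le(\sigma/S)(\psi,\mathcal L\psi).
$$

So the blocks of $U'^{1/2}\mathcal L^{-1}U'^{1/2}$ within clusters have norm at most $\sigma/S$. The part between clusters has non-negative entries and norm at most $\sigma e_0$. Hence $U'\le\vartheta\mathcal L$ and $\mathcal L-U\ge\delta_1$. This proves (A1) for any $r_1\le\delta_1/3$.

**Removing the bad sites.** Let $\hat G$ be the resolvent of the subtree in (5), with end potentials $x,y\le0$. Call the ends $i$ and $j$. Let $G'$ be the resolvent of the same operator restricted to good sites and extended by zero.

The semigroup of this restricted operator is bounded entrywise by that of $A+U$ on the full tree. So for $\operatorname{Re}z\ge K+1-2r_1$, $G'$ is bounded entrywise in modulus by

$$
\bar G=(K+1-2r_1-A-U)^{-1},\qquad\|\bar G\|\le1/r_1 .
$$

Let $B$ be the bad set. For $\operatorname{Im}z>0$, the Schur complement formula gives

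$$
|\hat G(i,j)-G'(i,j)|\le\frac{\|w_i\|\,\|w_j\|}{\operatorname{Im}z},\qquad w_i=1_B(1+A\bar G)\delta_i .
$$

Any two sites are exchanged by an automorphism of the tree, and the joint law of $B$ and $\bar G$ is invariant. Hence

$$
\langle\|w_i\|^2\rangle=\sum_l\big\langle1_B(l)\,(1+A\bar G)(l,i)^2\big\rangle=\Big\langle1_B(i)\sum_l(1+A\bar G)(i,l)^2\Big\rangle\le Cq .
$$

Therefore $|F_n-\langle G'(i,j)\rangle|\le Cq/\operatorname{Im}z$, uniformly in $n$, $x$ and $y$.

**Continuation in $z$.** Both $F_n$ and $\langle G'(i,j)\rangle$ are holomorphic and uniformly bounded in a fixed disc around $K+1$. For any small $\eta'>0$, their difference is $O(q^{1-\eta'})$ on the part where $\operatorname{Im}z\ge q^{\eta'}$.

Apply the two-constants theorem below the chord $\operatorname{Im}z=q^{\eta'}$. Seen from a small enough concentric disc, this chord has harmonic measure at least $1-\eta'$. On that smaller disc the difference is therefore $O(q^{1-2\eta'})$. Since $\langle G'(i,j)\rangle$ is real for real $z$, it cancels in $k_n=(F_n^\sharp-F_n)/2\pi i$. Thus

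$$
\sup_n\|k_n(z)\|_0=O(q^{1-2\eta'}) .
$$

**Continuation in $t$.** By section 4.2, for each $J$ and for $z$ close enough to $K+1$, the function

$$
k(t,z)\prod_{j<J}(1-t\mu_j)(1-t\mu_j^\sharp)
$$

is holomorphic and uniformly bounded for $|t|\le K^{2J}$. For $|t|\le1/2$ it is $O(q^{1-2\eta'})$. If $J$ is large, the three circles theorem shows that it is $O(q^{1-3\eta'})$ for $|t|\le K^2$.

On that disc the factors with $j\ge1$ are bounded away from zero, so $\|N\|_0=O(q^{1-3\eta'})$. Taking $\sigma$ close to $S$ and $\eta'$ small gives (23).
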